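\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemm}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{theo}[subsection]{Theorem}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}
\newcommand{\T}{\mathbf T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title{\bf Non-vanishing modulo $l$ of central values in prime level, beyond the square root of the level.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, for every prime $l$, the Hecke translates of the winding element of $X_0(p)$ span modulo $l$ a space of dimension $\gg p^{2/3}/(\log p)^3$. If $l$ does not divide the discriminant of the Hecke algebra, at least that many newforms of weight two and level $p$ have a central value which is non-zero modulo $l$. The expected bound, of order $p$, is not reached.
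\end{abstract}

\tableofcontents

\section{Presentation of the results.}

\subsection{Introduction.}
{\it A positive proportion of the newforms $f$ of weight two and large prime level $p$ satisfy $L(f,1)\neq 0$ (see \cite{KM}, \cite{IS}). Equivalently, the Hecke translates $T_ne$ of the winding element span a positive proportion of the rational homology of $X_0(p)$. One expects the same to hold modulo a fixed prime $l$, where the analytic proofs do not apply.

The lower bounds available modulo $l$ come from work on the torsion of elliptic curves (\cite{Merel}, \cite{Parent}, \cite{DKSS}). For instance, Proposition 1.7 of \cite{Parent} gives $\gg p^{1/6}$ translates which are independent over every field. Over $\Q$, VanderKam \cite{VDK} proved that the first $p^{1/2-\varepsilon}$ translates are independent. The exponent $1/2$ is a natural limit for the combinatorial arguments: $T_ne$ is a sum of Manin symbols indexed by fractions of height at most $n$, and these fractions start to collide modulo $p$ when $n$ has size $\sqrt p$. The same exponent occurs in the theorem of Burungale and Sun on Dirichlet $L$-values modulo a prime \cite{BS}.

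Our aim is to pass this limit. We obtain the exponent $2/3$, for all primes $l$ at once (Theorem \ref{main} and Corollary \ref{modl} below). This is a partial result, and the problem of the positive proportion remains open.}

\subsection{Outline of the proof.}
Let $p$ be a prime number. Put
$$H=H_1(X_0(p);\Z)\ \subset\ H'=H_1(X_0(p),\mathrm{cusps};\Z).$$
Since there are two cusps, $H'=H\oplus\Z\{0,\infty\}$. By the theorem of Manin and Drinfeld, integration of holomorphic differentials gives a Hecke-equivariant map $H'\to H\otimes\Q$ which is the identity on $H$. The {\it winding element} $e$ is the image of $\{0,\infty\}$ (this is the definition of \cite{Mazur}, up to sign). We write $\T$ for the ring generated by the Hecke operators acting on $H$.

To show that elements of $H'$ are independent, we intersect them with loops. Let $u,k$ be positive integers with $\gcd(u,pk)=1$, and fix integers $b,d$ such that $ud-pkb=1$. The matrix
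$$\gamma=\begin{pmatrix}u&b\\ pk&d\end{pmatrix}\in\Gamma_0(p)$$
defines a loop on the open curve $Y_0(p)$. Intersection with this loop is a linear form $\lambda_{u,k}:H'\to\Z$, which we compute in Section 2.

\begin{prop}\label{formula}
For $1\le n<p$,
$$\lambda_{u,k}\bigl(T_n\{0,\infty\}\bigr)=\sum_{m\mid n}\left(\Bigl\lceil\frac{mk}{u}\Bigr\rceil+\Bigl\lfloor\frac{mb}{u}\Bigr\rfloor\right)+S_{u,k}(n).$$
Here $S_{u,k}(n)$ is the sum of $\sgn(A)$ over the $(A,R,B,P)\in\Z^4$ which satisfy
$$un=AR+pBP,\qquad AR>0,\quad B>0,\quad P>0,$$
$$P\equiv kA\pmod u,\qquad R\equiv -pkB\pmod u .$$
\end{prop}

\noindent{\bf Remark.} {\it Intersecting $T_ne$ with explicit loops is the method of Merel \cite{Merel} and of Oesterl\'e (see \cite{DKSS}). The sum $S_{u,k}$ has the shape of a coefficient of a product of two Eisenstein series of weight one, in agreement with \cite{BG}. It vanishes for $un\le p$, and the exact averages of Michel and Ramakrishnan \cite{MR} have a stable range of the same kind. We shall work just outside this range. The first sum will be eliminated, and all our information will come from $S_{u,k}$.}

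\medskip
The first non-zero value of $S_{u,k}$ can be located exactly. For $3\le u<\sqrt p$, put
$$\cN_u=\{\,n\in\Z\ :\ un=p+AR\ \text{ for some integers } A,R\ge1\text{ with }A+R<u\,\}.$$
Since $AR<u^2/4$, every $n\in\cN_u$ satisfies
\begin{equation}\label{window}
\frac pu<n<\frac pu+\frac u4 .
\end{equation}

\begin{lemm}\label{first}
Let $3\le u<\sqrt p$ and $n_0\in\cN_u$. There is a positive integer $k$ prime to $u$ such that $S_{u,k}(n)=0$ for $1\le n<n_0$, and $S_{u,k}(n_0)=1$.
\end{lemm}

After M\"obius inversion, the first sum of Proposition \ref{formula} becomes a linear function of $n$ plus a function of period $u$. A single difference operator kills these terms for many values of $u$ at once, and it does not move the first non-zero value of the remaining term. This gives a triangular system, and in Section 3 we deduce:

\begin{prop}\label{triangle}
Let $\cU$ be a non-empty set of integers $u$ with $3\le u<\sqrt p$, such that
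$$\sum_{u\in\cU}u\ \le\ \frac{p}{\max\cU}\,.$$
Put $\cN=\bigcup_{u\in\cU}\cN_u$. There are elements
$$\Theta_n\in H\cap(\Z T_1e+\dots+\Z T_ne)\qquad(n\in\cN)$$
which form a basis of a direct summand of the $\Z$-module $H$.
\end{prop}

It remains to count the elements of $\cN$. This is done in Section 4, using the following estimate.

\begin{lemm}\label{count}
There are absolute constants $u_0$ and $c_0>0$ such that
$$\#\cN_u\ge c_0\,\frac{u}{(\log u)^3}\qquad\text{whenever }u_0\le u<\sqrt p .$$
\end{lemm}

A suitable choice of $\cU$ then gives the main result.

\begin{theo}\label{main}
There are absolute constants $p_0$ and $c>0$ with the following property. Let $p\ge p_0$ be prime, and let $N$ be an integer with $9\sqrt p\le N\le p^{2/3}$. Then the group $\Z T_1e+\dots+\Z T_Ne$ contains a direct summand of $H$ of rank at least $cN/(\log p)^3$.
\end{theo}

To state the consequences, let $l$ be a prime and fix an isomorphism $\C\simeq\overline{\Q}_l$. Let $\cO$ be the valuation ring of $\overline{\Q}_l$ and $\mathfrak m$ its maximal ideal. Let $H^+$ be the part of $H$ fixed by complex conjugation. For a normalized newform $f\in S_2(\Gamma_0(p))$, let $\Omega_f$ be a number of least valuation among the periods $2\pi i\int_\eta f(z)\,dz$, with $\eta\in H^+$.

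\begin{cor}\label{modl}
There is an absolute constant $c'>0$ such that, for every prime $p\ge p_0$ and every prime $l$, the following hold.
\begin{enumerate}
\item The image of $\T e\cap H$ in $H/lH$ has dimension at least $c'p^{2/3}/(\log p)^3$.
\item If $l$ does not divide the discriminant of $\T$, at least $c'p^{2/3}/(\log p)^3$ newforms $f\in S_2(\Gamma_0(p))$ satisfy $L(f,1)/\Omega_f\notin\mathfrak m$.
\item Suppose that $l\nmid 2p$ and $9\sqrt p\le N\le p^{2/3}$. In characteristic $l$, the natural map from the symmetric power $X_0(p)^{(N)}$ to the winding quotient of $J_0(p)$ has a differential of rank at least $cN/(\log p)^3-1$ at the point $(\infty,\dots,\infty)$.
\end{enumerate}
\end{cor}

\noindent{\bf Remarks.} {\it Theorem \ref{main} is a lower bound for a rank. It does not assert that $T_1e,\dots,T_Ne$ are all independent, so it does not provide a formal immersion.

The exponent $2/3$ is the limit of this argument. The integers $u$ of size $U$ give about $U^2$ loops, and by (\ref{window}) the sets $\cN_u$ lie in an interval of length about $p/U$. These two quantities agree when $U=p^{1/3}$.}

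\medskip
Sections 2 to 5 prove these statements in the order in which they were given.

\section{Intersection numbers on $X_0(p)$.}

\subsection{Notation and recollections.}
Fix $n$ with $1\le n<p$, and let $\Delta_n$ be the set of matrices
$$M=\begin{pmatrix}A&B\\ pC&D\end{pmatrix},\qquad A,B,C,D\in\Z,\qquad AD-pBC=n .$$
The matrices with $C=0$, $A>0$ and $0\le B<D$ represent $\Gamma_0(p)\backslash\Delta_n$ (\cite{Shimura}, Proposition 3.36). The class $T_n\{0,\infty\}$ is the sum of the corresponding symbols $\{B/D,\infty\}$. The inverse image of this chain in the upper half plane is therefore the locally finite sum of the oriented geodesics $M\{0,\infty\}$, for $M\in\Delta_n/\pm1$. As $p\nmid n$, we always have $D\neq0$, and we represent each class modulo $\pm1$ by the matrix with $D>0$.

The side of $M\{0,\infty\}$ on which a point $z=x+iy$ lies is given by
\begin{equation}\label{side}
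\sigma_M(z)=\sgn\operatorname{Re}(M^{-1}z)=\sgn\bigl((Dx-B)(A-pCx)-pCD\,y^2\bigr).
\end{equation}
Suppose that $z$ is not an elliptic point and lies on none of these geodesics. The same then holds for $\gamma z$. Join $z$ to $\gamma z$ by a path which avoids the elliptic points and is transverse to the geodesics. Its signed number of crossings with $M\{0,\infty\}$ is $\frac12(\sigma_M(\gamma z)-\sigma_M(z))$. Hence, with the corresponding sign convention for the intersection pairing,
\begin{equation}\label{cross}
\lambda_{u,k}\bigl(T_n\{0,\infty\}\bigr)=\sum_{M\in\Delta_n,\ D>0}\frac{\sigma_M(\gamma z)-\sigma_M(z)}{2}\,,
\end{equation}
and only finitely many terms are non-zero.

For $M\in\Delta_n$ we put
$$P=kA-uC,\qquad R=uD-pkB .$$
Expanding the products gives
\begin{equation}\label{ident}
PD+CR=kn,\qquad AR+pBP=un .
\end{equation}

\subsection{Proof of Proposition \ref{formula}.}
Put $x_0=-d/(pk)$ and $x_1=u/(pk)$. We use (\ref{cross}) with
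$$z=x_0+iY,\qquad \gamma z=x_1+\frac{i}{p^2k^2Y},$$
where $Y>n$ is large.

\medskip\noindent{\bf First step: the vertical lines.} If $C=0$, then $AD=n$ and $\sigma_M(z)=\sgn(x-B/D)$. The denominators of $x_0$ and $x_1$ are divisible by $p$, so neither number has the form $B/D$. For a given $D\mid n$, the sum over $B$ in (\ref{cross}) is thus $\lfloor Dx_1\rfloor-\lfloor Dx_0\rfloor$. We have
$$-Dx_0=\frac{Db}{u}+\frac{D}{upk},\qquad 0<\frac{D}{upk}<\frac1u,$$
so $-\lfloor Dx_0\rfloor=\lfloor Db/u\rfloor+1$. Moreover $\lfloor Dx_1\rfloor$ is the number of $B>0$ for which $R>0$. The vertical lines therefore contribute
\begin{equation}\label{vert}
\sum_{D\mid n}\Bigl(\Bigl\lfloor\frac{Db}{u}\Bigr\rfloor+1\Bigr)\ +\ \#\{M\in\Delta_n:\ D>0,\ C=0,\ B>0,\ R>0\}.
\end{equation}

\medskip\noindent{\bf Second step: the half circles.} If $C\ne0$, the geodesic is a half circle of diameter $n/(p|C|D)<Y$, and $\sigma_M(z)=-\sgn(C)$. By (\ref{side}),
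$$\sigma_M(\gamma z)=\sgn\Bigl(\frac{PR}{pk^2}-pCD\,y^2\Bigr),\qquad y=\frac1{p^2k^2Y}\,.$$
If $PRC\le0$, this equals $-\sgn(C)$ for every $Y$, and $M$ contributes nothing.

If $PRC>0$, the integers $PD$ and $CR$ have the same sign. By (\ref{ident}) they are positive, with sum $kn$. This leaves finitely many possibilities for $(P,D,C,R)$, and hence for $M$. For $Y$ large, all of them satisfy $\sigma_M(\gamma z)=\sgn(C)$.

For such a $Y$, the points $z$ and $\gamma z$ lie on none of the geodesics, and the half circles contribute
\begin{equation}\label{circ}
\sum_{D>0,\ P>0,\ CR>0}\sgn(C).
\end{equation}

\medskip\noindent{\bf Third step: the terms with $B\le0$.} Consider a term of (\ref{circ}) with $B\le0$. Then $R>0$, so $C>0$, and $kA=P+uC>0$. If $B<0$ we get $n=AD+p|B|C>p$, which is excluded.

If $B=0$, the conditions are $AD=n$ and $0<C<kA/u$. These terms contribute $\sum_{A\mid n}(\lceil kA/u\rceil-1)$. Adding the first sum of (\ref{vert}), we obtain the first sum in the proposition.

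\medskip\noindent{\bf Fourth step: the terms with $B>0$.} Let $\mathcal A$ be the set of matrices with $B>0$ which are counted in (\ref{vert}) or in (\ref{circ}). Each of them is counted with the weight $\sgn(R)$. We claim that
\begin{equation}\label{claim}
\mathcal A=\{M\in\Delta_n:\ B>0,\ P>0,\ AR>0\}.
\end{equation}

Let $M\in\mathcal A$. If $C=0$, then $A=n/D$, $P=kA$ and $R$ are positive. If $C>0$, then $P$, $R$ and $A=(P+uC)/k$ are positive. If $C<0$, then $P>0$ and $R<0$, and the inequality $AD+pB|C|=n<p$ forces $A<0$. In each case $P>0$ and $AR>0$.

Conversely, let $M$ belong to the right-hand side of (\ref{claim}). Suppose that $A,R>0$. Then $uD=R+pkB>0$, and $C<0$ would give $n>p$. So $D>0$ and $C\ge0$, and $M\in\mathcal A$. Suppose that $A,R<0$. Then $uC=kA-P<0$, and $D\le0$ would give $n\ge p$. So $D>0$ and $CR>0$, and again $M\in\mathcal A$. This proves (\ref{claim}).

Finally, $M\mapsto(A,R,B,P)$ is a bijection from $\Delta_n$ onto the set of integer solutions of
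$$AR+pBP=un,\qquad P\equiv kA\pmod u,\qquad R\equiv-pkB\pmod u .$$
Its inverse is given by $C=(kA-P)/u$ and $D=(R+pkB)/u$. Since $\sgn(R)=\sgn(A)$ on $\mathcal A$, the contribution of $\mathcal A$ is $S_{u,k}(n)$. $\Box$

\medskip\noindent{\bf Remark.} {\it Take $p=11$, $u=3$ and $k=b=1$. For $n=1,\dots,5$, the first sum takes the values $1,2,3,5,4$, and $S_{3,1}$ takes the values $0,0,0,1,1$. The totals $1,2,3,6,5$ are the values of $\frac15\bigl(4\sum_{m\mid n}m+a_n\bigr)$, where $\sum a_nq^n=q-2q^2-q^3+2q^4+q^5+\cdots$ is the newform of level $11$.}

\section{A triangular system.}

\subsection{Proof of Lemma \ref{first}.}
Write $un_0=p+A_0R_0$, with $A_0,R_0\ge1$ and $A_0+R_0<u$. As $u$ is prime to $p$, it is prime to $A_0$. Let $k$ be a positive inverse of $A_0$ modulo $u$. From $A_0R_0\equiv-p$ we get $R_0\equiv-pk\pmod u$.

Let $n\le n_0$, and let $(A,R,B,P)$ be a quadruple counted by $S_{u,k}(n)$. We have $un<p+u^2/4<2p$, so $B=P=1$. The remaining conditions are
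$$0<AR=un-p\le A_0R_0,\qquad A\equiv A_0\pmod u,\qquad R\equiv R_0\pmod u .$$
If $A$ and $R$ were negative, we would have
$$AR\ge(u-A_0)(u-R_0)=A_0R_0+u(u-A_0-R_0)>A_0R_0 .$$
So they are positive, with $A\ge A_0$ and $R\ge R_0$. This forces $(A,R)=(A_0,R_0)$ and $n=n_0$. The quadruple $(A_0,R_0,1,1)$ is indeed counted by $S_{u,k}(n_0)$, with sign $+1$. $\Box$

\subsection{Proof of Proposition \ref{triangle}.}
{\bf First step: M\"obius inversion.} Put $E_0=0$ and
$$E_n=\sum_{m\mid n}\mu(n/m)\,T_m\{0,\infty\}\in H'\qquad(1\le n<p).$$
Proposition \ref{formula} gives
\begin{equation}\label{En}
\lambda_{u,k}(E_n)=\ell_{u,k}(n)+S^*_{u,k}(n)\qquad(0\le n<p),
\end{equation}
where $S^*_{u,k}(0)=0$ and
$$\ell_{u,k}(n)=\Bigl\lceil\frac{nk}{u}\Bigr\rceil+\Bigl\lfloor\frac{nb}{u}\Bigr\rfloor,\qquad
S^*_{u,k}(n)=\sum_{m\mid n}\mu(n/m)\,S_{u,k}(m).$$

The cusps $B/D$ with $0<D<p$ are all equivalent to $0$. So $T_m\{0,\infty\}$ is congruent modulo $H$ to $\bigl(\sum_{D\mid m}D\bigr)\{0,\infty\}$, and
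\begin{equation}\label{boundary}
E_n\equiv n\{0,\infty\}\pmod H .
\end{equation}

\medskip\noindent{\bf Second step: the difference operator.} Put $\delta=1+\sum_{u\in\cU}u$, and write
$$\Pi(X)=(1-X)\prod_{u\in\cU}(1-X^u)=\sum_{i=0}^{\delta}\pi_iX^i .$$
The coefficients $\pi_i$ are integers, and $\pi_0=1$. By (\ref{window}) and the hypothesis on $\cU$, every $n\in\cN$ satisfies $\delta\le n<p$. We may therefore define
$$\Theta_n=\sum_{i=0}^{\delta}\pi_i\,E_{n-i}\qquad(n\in\cN).$$

The polynomial $\Pi$ is divisible by $(1-X)^2$, so $\sum_i\pi_i(n-i)=0$. By (\ref{boundary}), $\Theta_n$ lies in $H$. It is then equal to its own image under the map $H'\to H\otimes\Q$, and so it lies in $\Z T_1e+\dots+\Z T_ne$.

Let $u\in\cU$. For all $m\in\Z$ we have $\ell_{u,k}(m)-\ell_{u,k}(m-u)=k+b$, which does not depend on $m$. Since $\Pi$ is divisible by $(1-X)(1-X^u)$, it follows that $\sum_i\pi_i\,\ell_{u,k}(n-i)=0$. Hence (\ref{En}) gives
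\begin{equation}\label{Theta}
\lambda_{u,k}(\Theta_n)=\sum_{i=0}^{\delta}\pi_i\,S^*_{u,k}(n-i)\qquad(u\in\cU,\ n\in\cN).
\end{equation}

\medskip\noindent{\bf Third step: triangularity.} For each $n_0\in\cN$, choose $u\in\cU$ with $n_0\in\cN_u$, and then $k$ as in Lemma \ref{first}. Put $\lambda^{(n_0)}=\lambda_{u,k}$. The function $S^*_{u,k}$, like $S_{u,k}$, vanishes below $n_0$ and takes the value $1$ at $n_0$. By (\ref{Theta}), for $n\in\cN$,
$$\lambda^{(n_0)}(\Theta_n)=0\quad\text{if }n<n_0,\qquad\qquad\lambda^{(n_0)}(\Theta_{n_0})=1 .$$
The $\Theta_n$ define a map $\Z^{\cN}\to H$, and the $\lambda^{(n_0)}$ define a map $H\to\Z^{\cN}$. The matrix of the composite is triangular with diagonal entries equal to $1$, so it is invertible over $\Z$. The first map is therefore a split injection. $\Box$

\section{Counting lemma.}

\subsection{Proof of Lemma \ref{count}.}
There are $\varphi(u)$ pairs $(A,R)$ with $0<A,R<u$ and $AR\equiv-p\pmod u$. The involution $(A,R)\mapsto(u-A,u-R)$ exchanges the pairs with $A+R<u$ and those with $A+R>u$. A pair with $A+R=u$ satisfies $A^2\equiv p\pmod u$. There are at most $2^{\omega(u)+1}$ such pairs, where $\omega(u)$ is the number of primes dividing $u$. So for $u$ large, at least $\varphi(u)/3$ pairs satisfy $A+R<u$.

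The products $AR$ of these pairs take exactly $\#\cN_u$ values. Each value $m$ is taken at most $\tau(m)$ times, where $\tau$ is the number of divisors. By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
\frac{\varphi(u)^2}{9}\ \le\ \#\cN_u\sum_{\substack{m\le u^2\\ m\equiv-p\ (\mathrm{mod}\ u)}}\tau(m)^2 .
\end{equation}

We apply Theorem 1 of \cite{Shiu} to the multiplicative function $\tau^2$. It states that, uniformly for $\gcd(a,u)=1$, $u<x^{2/3}$ and $x$ large,
$$\sum_{\substack{m\le x\\ m\equiv a\ (\mathrm{mod}\ u)}}\tau(m)^2\ \ll\ \frac{x}{\varphi(u)\log x}\,\exp\Bigl(\sum_{q\le x,\ q\nmid u}\frac4q\Bigr),$$
where $q$ runs over primes. Take $x=u^2$. By Mertens' theorem, the right-hand side is
$$\ll\ \frac{u^2}{\varphi(u)}\Bigl(\frac{\varphi(u)}{u}\Bigr)^4(\log u)^3\ \le\ \frac{\varphi(u)^2}{u}\,(\log u)^3 .$$
With (\ref{CS}), this gives $\#\cN_u\gg u/(\log u)^3$. $\Box$

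\subsection{Proof of Theorem \ref{main}.}
Put $U=\lceil 2p/N\rceil$. For $p$ large, the bounds on $N$ give
$$\max(3,u_0,p^{1/3})\le U\le\frac{\sqrt p}{4},\qquad U\le\frac{3p}{N}\,.$$
Put $s=\lceil 4U^3/p\rceil$ and $h=\lfloor U/s\rfloor$. Then $4U^3/p\le s\le 5U^3/p\le U$, and so
$$\frac{p}{10\,U^2}\le h\le\frac{p}{4\,U^2}\,.$$
We take
$$\cU=\{U,\ U+s,\ \dots,\ U+(h-1)s\}.$$
Its elements lie in $[U,2U)$, so they are less than $\sqrt p$. Their sum is at most $2Uh\le p/(2U)$. Thus Proposition \ref{triangle} applies to $\cU$.

If $u<u'$ both belong to $\cU$, then
$$\frac pu-\frac p{u'}\ \ge\ \frac{ps}{4U^2}\ \ge\ U\ >\ \frac{u'}4 .$$
By (\ref{window}), the sets $\cN_u$ are pairwise disjoint. Lemma \ref{count} now gives
$$\#\cN\ \ge\ h\cdot\frac{c_0U}{(\log p)^3}\ \ge\ \frac{c_0}{10}\cdot\frac{p}{U(\log p)^3}\ \ge\ \frac{c_0}{30}\cdot\frac{N}{(\log p)^3}\,.$$

By (\ref{window}) again, every $n\in\cN$ satisfies $n<p/U+U/2\le 2p/U\le N$. So the direct summand given by Proposition \ref{triangle} is contained in $\Z T_1e+\dots+\Z T_Ne$. $\Box$

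\section{Central values and tangent spaces.}
We prove Corollary \ref{modl}. Let $\theta_1,\dots,\theta_r$ be a basis of the direct summand of Theorem \ref{main}. Write $\theta_i=t_ie$, with $t_i\in\Z T_1+\dots+\Z T_N$. For the first two assertions we take $N=\lfloor p^{2/3}\rfloor$, enlarging $p_0$ if necessary.

\medskip\noindent{\bf Proof of 1.} The $\theta_i$ belong to $\T e\cap H$. They are part of a basis of $H$, so they remain independent in $H/lH$. $\Box$

\medskip\noindent{\bf Proof of 2.} Let $g$ be the genus of $X_0(p)$. For each of the $g$ newforms $f$, consider the linear form
$$\phi_f:H^+\otimes\C\to\C,\qquad \phi_f(\eta)=\frac{2\pi i}{\Omega_f}\int_\eta f(z)\,dz .$$
These forms are a basis of the dual of $H^+\otimes\C$. For $t\in\T$ they satisfy $\phi_f\circ t=t(f)\,\phi_f$, where $t(f)\in\cO$ is the eigenvalue of $t$ on $f$. By the choice of $\Omega_f$, we have $\phi_f(H^+\otimes\cO)=\cO$.

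Since $l$ does not divide the discriminant of $\T$, the eigenvalues identify $\T\otimes\cO$ with $\cO^g$. Its idempotents split $H^+\otimes\cO$ into $g$ modules of rank one. The form $\phi_f$ maps one of them isomorphically onto $\cO$ and vanishes on the others. Hence
$$(\phi_f)_f:H^+\otimes\cO\longrightarrow\cO^g$$
is an isomorphism.

Complex conjugation fixes $e$ and commutes with $\T$. So the $\theta_i$ lie in $H^+$, and they span a direct summand of it. The matrix $(\phi_f(\theta_i))_{f,i}$ therefore has rank $r$ modulo $\mathfrak m$, and at least $r$ of its rows are non-zero modulo $\mathfrak m$. We have
$$\phi_f(\theta_i)=t_i(f)\,\phi_f(e)=-\,t_i(f)\,\frac{L(f,1)}{\Omega_f}\,,$$
so $L(f,1)/\Omega_f\notin\mathfrak m$ for each of these rows. $\Box$

\medskip\noindent{\bf Proof of 3.} Let $I_e$ be the annihilator of $e$ in $\T$, so that the winding quotient is $J_0(p)/I_eJ_0(p)$. We use two results of \cite{Parent}. By Theorem 4.9 there, the tangent space at zero of this quotient over $\Z[1/2p]$ is free of rank one over $(\T/I_e)\otimes\Z[1/2p]$, with basis $d/dq$. By Corollary 4.16 there, the image of the differential under consideration is spanned by the vectors $T_n(d/dq)$, for $1\le n\le N$. Its rank in characteristic $l$ is thus the dimension of the span of $T_1e,\dots,T_Ne$ in $\T e/l\T e$.

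Let $K\subset\F_l^r$ be the space of linear relations between the images of the $\theta_i$ in $\T e/l\T e$. Given an element of $K$, lift it to $(a_i)\in\Z^r$ and take the class of $\frac1l\sum a_i\theta_i$ in $(\T e+H)/H$. This defines a homomorphism $K\to(\T e+H)/H$. It is injective, because the $\theta_i$ are part of a basis of $H$.

Since $H'=H\oplus\Z\{0,\infty\}$, we have $\T e\subset H+\Z e$. The group $(\T e+H)/H$ is therefore cyclic, and $\dim K\le1$. So the rank is at least $r-1$. $\Box$

\begin{thebibliography}{Michel--Ramakrishnan 12}

\bibitem[Borisov--Gunnells 01]{BG}
L. Borisov, P. Gunnells, {\it Toric modular forms and nonvanishing of $L$-functions}, J. reine angew. Math. 539, pages 149--165 (2001).

\bibitem[Burungale--Sun 20]{BS}
A. Burungale, H.-S. Sun, {\it Quantitative non-vanishing of Dirichlet $L$-values modulo $p$}, Math. Ann. 378, pages 317--358 (2020).

\bibitem[DKSS 23]{DKSS}
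M. Derickx, S. Kamienny, W. Stein, M. Stoll, {\it Torsion points on elliptic curves over number fields of small degree}, Algebra \& Number Theory 17, no.~2 (2023). For Oesterl\'e's argument, see the appendix of the preprint arXiv:1707.00364.

\bibitem[Iwaniec--Sarnak 00]{IS}
H. Iwaniec, P. Sarnak, {\it The non-vanishing of central values of automorphic $L$-functions and Landau--Siegel zeros}, Israel J. Math. 120, pages 155--177 (2000).

\bibitem[Kowalski--Michel 99]{KM}
E. Kowalski, P. Michel, {\it The analytic rank of $J_0(q)$ and zeros of automorphic $L$-functions}, Duke Math. J. 100, pages 503--542 (1999).

\bibitem[Mazur 77]{Mazur}
B. Mazur, {\it Modular curves and the Eisenstein ideal}, Publ. Math. IH\'ES 47, pages 33--186 (1977).

\bibitem[Merel 96]{Merel}
L. Merel, {\it Bornes pour la torsion des courbes elliptiques sur les corps de nombres}, Invent. Math. 124, pages 437--449 (1996).

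\bibitem[Michel--Ramakrishnan 12]{MR}
P. Michel, D. Ramakrishnan, {\it Consequences of the Gross--Zagier formulae: stability of average $L$-values, subconvexity, and non-vanishing mod $p$}, in {\it Number Theory, Analysis and Geometry}, Springer, pages 437--459 (2012).

\bibitem[Parent 99]{Parent}
P. Parent, {\it Bornes effectives pour la torsion des courbes elliptiques sur les corps de nombres}, J. reine angew. Math. 506, pages 85--116 (1999). Statements are numbered as in arXiv:alg-geom/9611022.

\bibitem[Shimura 71]{Shimura}
G. Shimura, {\it Introduction to the Arithmetic Theory of Automorphic Functions}, Princeton University Press (1971).

\bibitem[Shiu 80]{Shiu}
P. Shiu, {\it A Brun--Titchmarsh theorem for multiplicative functions}, J. reine angew. Math. 313, pages 161--170 (1980).

\bibitem[VanderKam 00]{VDK}
J. VanderKam, {\it Linear independence of Hecke operators in the homology of $X_0(N)$}, J. London Math. Soc. 61, pages 349--358 (2000).

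\end{thebibliography}
\end{document}
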